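\documentclass[10pt]{amsart}
\usepackage{amssymb}
\title{The Singer Conjecture for iterated graphs of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\zz}{\mathbb Z}
\newcommand{\nn}{\mathbb N}
\newcommand{\qq}{\mathbb Q}
\newcommand{\cc}{\mathbb C}
\newcommand{\ff}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\mex}{\operatorname{mex}}
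\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\begin{abstract}
Consider the groups built from the trivial group by repeatedly forming graphs of groups, with no restriction on the edge groups. The Singer Conjecture is proved, in all dimensions, for every closed aspherical manifold whose fundamental group is virtually of this kind. The Euler Characteristic Sign Conjecture follows for these manifolds. The splittings need not be realized by hypersurfaces, and the group need not be residually finite. More generally, the Action Dimension Conjecture of Davis and Okun holds for all such groups of type $FP_\infty$. The proof attaches a canonical skew field to the group in each characteristic, and shows that the one which computes $L^2$--Betti numbers has a $p$--adic valuation whose residue field is the one in characteristic $p$.
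\end{abstract}
\maketitle

\section{Introduction}\label{s:intro}
The Euler characteristic of a closed aspherical $2m$--manifold is conjectured to satisfy $(-1)^m\chi\ge0$. The Singer Conjecture would explain this by the vanishing of the $L^2$--Betti numbers outside the middle dimension. M. Davis and A. Edmonds \cite{DE} considered generalized Haken manifolds, which can be cut into contractible pieces along essential hypersurfaces. For these they reduced the sign question to the Charney--Davis Conjecture. B. Okun and K. Schreve \cite{OS} studied the Singer Conjecture by means of similar geometric hierarchies.

Recently S. Choi \cite{Choi} proved the Singer Conjecture when the fundamental group virtually embeds in a right-angled Artin group. This gives the Charney--Davis Conjecture, and so settles the sign for generalized Haken manifolds. A proof of the Singer Conjecture in dimension four appears in \cite{OAI}.

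A Haken hierarchy produces a sequence of splittings of the fundamental group, ending with trivial groups. We show that the splittings alone suffice. \emph{If a finite index subgroup of the fundamental group of a closed aspherical manifold is obtained from the trivial group by iterated graphs of groups, then the manifold satisfies the Singer Conjecture} (Theorem \ref{t:singer}). The edge groups need not satisfy Poincar\'e duality, or even be finitely generated, so there may be no aspherical hypersurface to cut along. The class contains all generalized Haken manifold groups and all subgroups of right-angled Artin groups. It is closed under subgroups and extensions, and it contains infinite simple groups. The same vanishing, above the middle dimension, is proved for proper actions on contractible manifolds that are not cocompact (Theorem \ref{t:action}).

The last step of the proof is Choi's diagonal argument in characteristic two. It needs a skew field $E$ over $\ff_2[G]$ with two properties: $\Tor_i^{\ff_2[G]}(E,E)$ vanishes for $i>0$, and Betti numbers over $E$ bound the $L^2$--Betti numbers from above. Choi obtains both with the help of residual nilpotence, which is not available here. We build $E$ from graphs of skew fields, as S. Fisher and P. S\'anchez-Peralta \cite{FSP} did for a single splitting. The construction can be iterated only if the skew fields of two adjacent vertex groups induce the same skew field on the edge group. The comparison with characteristic zero raises a similar problem for valuations. In both cases the rank of a matrix is governed by a distinguished system of subspaces, and we introduce enough symmetry to force these subspaces to be defined over the right subfields. In characteristic zero we also use the Atiyah Conjecture for these groups, recently proved in \cite{SA}. The statement about Euler characteristics does not depend on \cite{SA}.

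Section \ref{s:fields} contains the linear algebra of graphs of fields. In Section \ref{s:canonical} we construct the canonical fields and give examples of the groups involved. Section \ref{s:ranks} compares ranks in characteristic $p$ with von Neumann ranks. The applications to manifolds are in Section \ref{s:singer}.

\section{Graphs of Fields and Sheaves}\label{s:fields}
Fields are allowed to be skew. Groups and graphs are countable. If a ring $R$ maps to a given field, then $\gen R$ is the subfield generated by its image.

\subsection{Localizations}
A \emph{localization} of $R$ is an $R$--ring of the form $R_\Sigma$, obtained by universally inverting a set $\Sigma$ of square matrices. We use the following standard facts (see \cite[Chapter 7]{Cohn} and \cite[Chapter 4]{Sch}).
\begin{enumerate}
\item[(L1)] The map $R\to R_\Sigma$ is a ring epimorphism. A localization of a localization of $R$ is a localization of $R$.
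\item[(L2)] A field $E=\gen R$ is determined by the set $\Sigma$ of square matrices over $R$ that it inverts. The ring $R_\Sigma$ is local, with residue field $E$.
\item[(L3)] Every derivation from $R$ to an $R_\Sigma$--bimodule $Q$ extends to $R_\Sigma$. (Apply the universal property to the square-zero extension $R_\Sigma\oplus Q$.)
\end{enumerate}

\begin{lemma}\label{l:galois}
Let $R_j$, $j\in J$, be subrings of $R$. Form $R'$ by adjoining units $x_{j,i}$, $i\in\nn$, subject only to the relations that $x_{j,i}$ commutes with $R_j$. Let $E$ be a field which is a localization of $R'$. Suppose $a\in E$ satisfies $x_{j,i}\,a=a\,x_{j',i}$ for all $i$. Then $a\in\gen{R_j}$ if $j=j'$, and $a=0$ otherwise.
\end{lemma}
\begin{proof}
The element $a$ lies in the field generated by $R$ and finitely many of the new units. Choose an index $i$ not occurring among them. There is a derivation $R'\to E\otimes_{\gen{R_j}}E$ that sends $x_{j,i}$ to $1\otimes1$ and kills $R$ and the other new units. Its extension to $E$ kills $a$. Applying it to the equation gives $1\otimes a=a\otimes1$ if $j=j'$, and $1\otimes a=0$ otherwise.
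\end{proof}

This will be combined with an elementary observation. A right subspace of $E^n$ has a unique basis matrix $(b_{rk})$ in reduced column echelon form. Let $r(k)$ be the pivot row of column $k$. If left multiplication by $\diag(x_1,\dots,x_n)$ preserves the subspace, then
\begin{equation}\label{e:echelon}
x_r\,b_{rk}=b_{rk}\,x_{r(k)}.
\end{equation}

\subsection{Graphs of fields}
Let $Y$ be a connected graph with a chosen spanning tree. An edge $e$ runs from $e^-$ to $e^+$. A \emph{graph of fields} $\cD$ consists of a field $D_v$ for each vertex, and a subfield $D_e\subset D_{e^+}$ with an embedding $\alpha_e:D_e\to D_{e^-}$ for each edge. A \emph{realization} of $\cD$ in a ring consists of homomorphisms $\phi_v$ defined on the $D_v$, together with units $t_e$, such that
\[
t_e\,\phi_{e^+}(a)\,t_e^{-1}=\phi_{e^-}(\alpha_e a)\qquad(a\in D_e).
\]
We usually omit $\phi_v$ from the notation. Given units $w_v$, we may replace $\phi_v$ by $w_v\phi_vw_v^{-1}$ and $t_e$ by $w_{e^-}t_ew_{e^+}^{-1}$. Taking for $w_v$ the product of the $t_e^{\pm1}$ along the path in the spanning tree from a root to $v$, we arrange that $t_e=1$ on the spanning tree. We call this \emph{normalizing} the realization.

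Let $S(\cD)$ be the ring with the universal normalized realization. It is a direct limit of rings made from fields by finitely many coproducts and HNN extensions over subfields. Hence it is a semifir, by theorems of Cohn \cite[Section 5.3]{CohnSF} and Dicks \cite{Dicks}; see also \cite{FSP}. The only consequence we need is that \emph{some localization of $S(\cD)$ is a field}, namely its universal field of fractions \cite[Section 7.5]{Cohn}.

\subsection{Sheaves and excess}
A \emph{sheaf} $V$ over $\cD$ consists of a space of columns $V_s=D_s^{n_s}$ for each vertex or edge $s$, almost all zero, together with matrices $A_e$ over $D_{e^+}$ and $B_e$ over $D_{e^-}$ of sizes $n_{e^+}\times n_e$ and $n_{e^-}\times n_e$. A \emph{subsheaf} is a family of right subspaces $U_s\subset V_s$ with $A_eU_e\subset U_{e^+}$ and $B_e\alpha_e(U_e)\subset U_{e^-}$. It becomes a sheaf once bases are chosen. Put
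\[
\ex(U)=\sum_e\dim U_e-\sum_v\dim U_v,\qquad \mex(V)=\max_{U\subset V}\ex(U).
\]
We have $\ex(U+U')+\ex(U\cap U')=\ex(U)+\ex(U')$. So there is a unique largest subsheaf of maximal excess, which we call the \emph{extremal subsheaf}.

A realization in a field $E$ gives a right linear map
\[
\partial:\bigoplus_eE^{n_e}\to\bigoplus_vE^{n_v},\qquad
\partial\zeta=\sum_e\,(A_e\zeta_e-B_et_e\zeta_e),
\]
where the two terms lie in the summands for $e^+$ and $e^-$. Normalizing does not change the rank of $\partial$. By restricting $\partial$ to a subsheaf we see that $\dim\ker\partial\ge\mex(V)$. The realization is \emph{generic} if equality holds for every $V$.

This is a version of J. Friedman's maximum excess \cite{Fr}, and of the formula for noncommutative rank in \cite{FR}; compare \cite[Section 4]{Chen}. The first implication below adapts the argument of \cite[Lemma 3.3]{Choi}.

\begin{proposition}\label{p:generic}
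For a field $E=\gen{S(\cD)}$ the following are equivalent.
\begin{enumerate}
\item $E$ is a localization of $S(\cD)$.
\item The map
\[
\beta:\bigoplus_eE\otimes_{D_e}E\to\bigoplus_vE\otimes_{D_v}E,\qquad
a\otimes_eb\mapsto a\otimes_{e^+}b-at_e^{-1}\otimes_{e^-}t_eb,
\]
is injective.
\item The realization in $E$ is generic.
\end{enumerate}
Up to isomorphism there is exactly one such field, the \emph{generic field} of $\cD$.
\end{proposition}
\begin{proof}
Assume (1). Let $Q$ be the source of $\beta$ and put $b_e=1\otimes_e1$. Replacing $t_e$ by $t_e(1+b_e)$ gives a realization in the square-zero extension $E\oplus Q$. Normalize it by units $1+w_v$, where $w_v\in Q$. The result is a derivation $\delta:S(\cD)\to Q$ with
\[
\delta a=w_va-aw_v\quad(a\in D_v),\qquad
\delta t_e=w_{e^-}t_e+t_eb_e-t_ew_{e^+}.
\]
Extend $\delta$ to $E$. By the first formula the map $a\otimes_vb\mapsto(\delta a+aw_v)b$ is well defined. It sends $\beta(a\otimes_eb)$ to
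\[
a\,(w_{e^+}+t_e^{-1}\delta t_e-t_e^{-1}w_{e^-}t_e)\,b=a\,b_e\,b.
\]
So it is a left inverse of $\beta$, and (2) holds.

Assume (2), and let $V$ be a sheaf. For $\zeta\in\ker\partial$ write $\zeta_e=\sum_i\xi_ia_i$, where $\xi_i\in V_e$ and $(a_i)$ is a left $D_e$--basis of $E$. The vectors $\xi_i$, for all $\zeta$ and $e$, generate a subsheaf with the same kernel. It suffices to show that $\partial$ is onto for this subsheaf, so suppose that it is all of $V$. Let $\lambda=(\lambda_v)$ be a row with $\lambda\partial=0$, and put $\mu_e=\lambda_{e^+}A_e=\lambda_{e^-}B_et_e$. For $\zeta\in\ker\partial$,
\[
\beta\Big(\sum_e\mu_e\otimes_e\zeta_e\Big)=\sum_v\lambda_v\otimes_v(\partial\zeta)_v=0.
\]
Thus $\mu_e\otimes_e\zeta_e=0$, which says that $\mu_e\xi_i=0$ for all $i$. It follows that $\mu_e=0$. The columns of the $A_e$ and $B_e$ span the vertex spaces, so $\lambda=0$. This proves (3).

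A field satisfying (1) exists. So it remains to show that (3) determines $E$. We may assume that $Y$ has an edge. Consider a system of equations $az=0$, where $a$ is a matrix over $S(\cD)$. Introduce new unknowns for the partial products, and copy unknowns along the spanning tree. We obtain an equivalent finite system in which each unknown belongs to a vertex. Each equation is either a $D_v$--linear equation among the unknowns at $v$, or an equation $z=t_ez'$ with $z$ at $e^-$ and $z'$ at $e^+$. After adding further copies, each unknown occurs exactly once in the equations of the second kind. Eliminating the unknowns on the left sides of these equations leaves the system $\partial\zeta=0$ for a sheaf that does not depend on $E$. Hence (3) determines the rank of $a$, and (L2) applies.
\end{proof}

\subsection{Descent}
An \emph{extension} $\cD\subset\cD'$ is a graph of fields over the same graph, with inclusions $D_s\subset D'_s$ that respect the edge maps. The matrices of a sheaf $V$ over $\cD$ define a sheaf $V_{\cD'}$, and $\mex(V)\le\mex(V_{\cD'})$.

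\begin{lemma}\label{l:descent}
Suppose that a set of automorphisms of $\cD'$ acts trivially on $\cD$, and that its fixed field in each $D'_e$ is $D_e$. Then $\mex(V_{\cD'})=\mex(V)$ for all $V$. Consequently the subfield generated by $S(\cD)$ in the generic field of $\cD'$ is the generic field of $\cD$.
\end{lemma}
\begin{proof}
The automorphisms preserve the extremal subsheaf $U'$ of $V_{\cD'}$. So they fix the echelon basis of each $U'_e$, which therefore has entries in $D_e$. These bases generate a subsheaf of $V$ of excess at least $\ex(U')$.
\end{proof}

\section{Iterated Graphs of Groups and Canonical Fields}\label{s:canonical}
We now attach a field to a group by induction over its splittings. The main point is that the result is compatible with passage to arbitrary subgroups.

\subsection{The class $\cH$}
The trivial group has \emph{height} $0$. For an ordinal $\kappa$, a group has height at most $\kappa$ if it acts on a tree, without inversions, with all vertex stabilizers of height less than $\kappa$. Let $\cH$ be the class of groups that have a height. It is the smallest class that contains the trivial group and is closed under forming fundamental groups of graphs of groups. Induction shows that these groups are torsion-free, that height does not increase on passing to a subgroup, and that $\cH$ is closed under extensions. We call a $G$--tree \emph{reducing} if its stabilizers have smaller height than $G$.

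Given a $G$--tree $T$, put $Y=G\backslash T$. Lift a spanning tree of $Y$ to $T$, and lift each remaining edge $e$ so that it ends at the lift of $e^+$. We identify vertices and edges of $Y$ with these lifts. Choose $t_e\in G$ carrying the initial vertex of the lifted edge to $e^-$, with $t_e=1$ on the spanning tree.

\subsection{Canonical fields}
A \emph{$G$--field} is a field $K$ with an action of $G$. We write $K[G]$ for the skew group ring. A field $E=\gen{K[G]}$ is \emph{canonical} if $\gen{L[H]}$ is a localization of $L[H]$ for every subgroup $H\le G$ and every $H$--invariant subfield $L\subset K$. In that case each $\gen{L[H]}$ is itself canonical.

\begin{theorem}\label{t:canonical}
Let $G\in\cH$ and let $K$ be a $G$--field.
\begin{enumerate}
\item $K[G]$ has a canonical field $E$, unique up to isomorphism over $K[G]$.
\item For any reducing tree, the canonical fields $D_s$ of the rings $K[G_s]$ form a graph of fields $\cD$, and $E$ is its generic field.
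\item $\Tor_i^{K[G]}(E,E)=0$ for all $i>0$.
\end{enumerate}
\end{theorem}
\begin{proof}
We use induction on the height, for all $K$ at once. For the trivial group $E=K$. Otherwise let $T$ be a reducing tree. Canonical fields of stabilizers are unique and restrict to canonical fields. So inclusion and conjugation by $t_e$ define the edge maps of $\cD$. Each $D_v$ is a localization of $K[G_v]$. By (L1) and the presentation of $G$ as the fundamental group of a graph of groups, $S(\cD)$ is the localization of $K[G]$ at the union of the corresponding sets of matrices.

\emph{Uniqueness.} A canonical field of $K[G]$ receives $S(\cD)$. Being a localization of $K[G]$, it is also a localization of $S(\cD)$. Hence it is the generic field of $\cD$.

\emph{Existence.} Fix $H$ and $L$. We must show that $\gen{L[H]}$, taken in the generic field of $\cD$, is a localization. Adjoin to $K$ units $x_{gH,i}$ commuting with $g(L)$, and units $x_{*,i}$ commuting with $K$, for $gH\in G/H$ and $i\in\nn$. The resulting ring is that of a graph of fields with one vertex. Let $K'$ be its generic field. The group $G$ acts on this ring, translating the cosets and fixing the $x_{*,i}$. By uniqueness of the generic field it acts on $K'$. Let $\cD'$ be the graph of canonical fields of the rings $K'[G_s]$, and let $E'$ be its generic field.

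The subfields $\gen{L[H_s]}$ of $E'$ are canonical, and they form a graph of fields $\cD_H$ over $H\backslash T$. We claim that its realization in $E'$ is generic. The same argument, with $x_{*,i}$ in place of $x_{H,i}$, applies to the pair $(K,G)$. The claim therefore shows that $\gen{K[G]}\subset E'$ is the generic field of $\cD$. It also shows that the subfield $\gen{L[H]}$ is a localization of $S(\cD_H)$, hence of $L[H]$, as required.

To prove the claim, choose lifts for $H\backslash T$ as above, with edge elements $h_e\in H$. Let $V$ be a sheaf over $\cD_H$. For a vertex or edge $s$ of $H\backslash T$, let $\bar s$ be its image in $Y$, and choose $g_s\in G$ with $g_s\bar s=s$ in $T$. Define a sheaf $V'$ over $\cD'$ by $V'_c=\bigoplus_{\bar s=c}(D'_c)^{n_s}$, with blocks
\[
g_{e^+}^{-1}A_e\,g_e\qquad\text{and}\qquad g_{e^-}^{-1}B_e\,h_e\,g_e\,t_{\bar e}^{-1}.
\]
The entries lie in the correct vertex fields, since $g_{e^+}^{-1}g_e$ fixes $\bar e^+$ and $g_{e^-}^{-1}h_eg_et_{\bar e}^{-1}$ fixes $\bar e^-$. The map associated with $V'$ is $\diag(g_v)^{-1}\,\partial\,\diag(g_e)$. Hence
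\[
\dim\ker\partial=\ex(U'),
\]
where $U'$ is the extremal subsheaf of $V'$.

The unit $x_{H,i}$ commutes with $L[H]$, and so with $A_e$, $B_e$ and $h_e$. Left multiplication by $g_s^{-1}x_{H,i}\,g_s=x_{g_s^{-1}H,\,i}$ on each block $s$ is therefore an automorphism of $V'$, and it preserves $U'$. For distinct $s$ over $c$, the cosets $g_s^{-1}H$ lie in distinct $G_c$--orbits, and their stabilizers in $G_c$ are the groups $g_s^{-1}H_sg_s$. The field $D'_c$ is a localization of $K'[G_c]$. By (L1) it is a localization of a ring as in Lemma \ref{l:galois}, with $R=K[G_c]$ and with $J$ a set of representatives for the $G_c$--orbits on $G/H\sqcup\{*\}$.

Apply that lemma to equation \eqref{e:echelon}. Each echelon basis vector of $U'_c$ lies in a single block $s$, and has entries in $g_s^{-1}\gen{L[H_s]}g_s$. Thus
\[
U'_c=\bigoplus_{\bar s=c}(g_s^{-1}U_s\,g_s)\,D'_c
\]
for certain subspaces $U_s\subset V_s$. They form a subsheaf $U$ of $V$, because inclusions of subspaces can be checked after extending scalars to $E'$. Since $\ex(U)=\ex(U')$, the claim follows. This proves (1) and (2).

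\emph{Vanishing of $\Tor$.} Put $R=K[G]$ and $R_s=K[G_s]$. Tensoring the augmented chain complex of $T$ with $E$ gives an exact sequence of left $R$--modules
\[
0\to\bigoplus_eR\otimes_{R_e}E\to\bigoplus_vR\otimes_{R_v}E\to E\to0.
\]
Since $R$ is free over $R_s$, and $E$ is free over $D_s$ on both sides,
\[
\Tor_i^R(E,R\otimes_{R_s}E)=E\otimes_{D_s}\Tor_i^{R_s}(D_s,D_s)\otimes_{D_s}E.
\]
This vanishes for $i>0$ by induction, and equals $E\otimes_{D_s}E$ for $i=0$. So $\Tor^R_i(E,E)$ vanishes for $i\ge2$. For $i=1$ it is the kernel of $\beta$, which is zero by Proposition \ref{p:generic}.
\end{proof}

\subsection{Some examples}
\subsubsection{Haken manifolds and cube complexes}
The fundamental group of a generalized Haken manifold is in $\cH$, since each cut gives a splitting \cite{DE}. So is the fundamental group of a compact nonpositively curved cube complex with embedded hyperplanes, whether or not the complex is special. In particular $\cH$ contains the finitely generated right-angled Artin groups and their subgroups.

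\subsubsection{Other groups}
The class contains all poly-free groups, the Baumslag--Solitar groups and Higman's group. By the Magnus hierarchy it contains all torsion-free one-relator groups. It contains every group acting freely on a finite product of trees and preserving the factors, including the torsion-free simple groups of Burger and Mozes \cite{BM}. It is closed under increasing unions, since these are graphs of groups over a ray.

\subsubsection{The reflection group trick}
Splitting along special subgroups shows that torsion-free subgroups of right-angled Coxeter groups are in $\cH$. Apply the reflection group trick \cite[Chapter 11]{Davis} to a compact aspherical manifold with fundamental group $\pi\in\cH$. The fundamental group of the resulting closed manifold is virtually an extension of $\pi$ by such a subgroup. So it is virtually in $\cH$. In this way every group in $\cH$ with a finite classifying space is a retract of the fundamental group of a manifold to which Theorem \ref{t:singer} applies.

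\section{Comparison of Ranks}\label{s:ranks}
Two other fields must be identified with the canonical one. The first is a $p$--adic lift, and the second lies in the algebra of affiliated operators. One criterion serves for both.

\subsection{Recognizing a generic realization}
Let $T$ be a $G$--tree and $K$ a $G$--field. Let $F$ be the free group on symbols $x_{e,i}$, where $e$ is an edge of $T$ and $i\in\nn$. Let $F_e$ be the subgroup generated by the symbols with a given $e$. The group $G$ permutes the symbols, and we let $F$ act trivially on $K$.

Suppose that $K[F\rtimes G]$ maps to a field $\Omega$. The subfields $D_s=\gen{K[G_s]}$ form a graph of fields $\cD$ realized in $\Omega$, and $F_e$ commutes with $D_e$. Given strictly lower triangular matrices $y_e\in\Mat_d(\zz[F_e])$, we obtain a \emph{twisted realization} in $\Mat_d(\Omega)$ by replacing $t_e$ with $t_e(1+y_e)$. For a sheaf $V$, let $\partial_y$ be the associated map, regarded as a matrix over $\Omega$.

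\begin{proposition}\label{p:criterion}
The realization of $\cD$ in $\Omega$ is generic, provided that
\begin{enumerate}
\item each $D'_v=\gen{K[F\rtimes G_v]}$ is a localization of $K[F\rtimes G_v]$; and
\item $\rk\partial_y\le d\rk\partial$ for all $V$, $d$ and $y$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $Z_e$ be the centralizer of $F_e$ in $\Omega$. Define an extension $\cD\subset\cZ$ whose vertex fields all equal $\Omega$, whose edge fields are the $Z_e$, and in which $\alpha_e$ is conjugation by $t_e$. We prove that
\[
\dim\ker\partial\le\mex(V_\cZ)\le\mex(V).
\]

The first inequality is a Wong sequence argument, as in \cite{IKQS}. The ring $P=\prod_e\zz[F_e]$ acts by left multiplication on the source of $\partial$. Write $\Phi\zeta=\sum_eB_et_e\zeta_e$. Given $y^1,\dots,y^{d-1}\in P$, place them on the subdiagonal of $y$. Then $\ker\partial_y$ consists of the sequences $(\zeta^1,\dots,\zeta^d)$ with
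\[
\partial\zeta^1=0,\qquad\partial\zeta^{j+1}=\Phi y^j\zeta^j .
\]
Each term is determined by its predecessors up to $\ker\partial$. By (2) the space of solutions has the largest possible dimension, $d\dim\ker\partial$. So every solution can be continued by one more term, for any choice of $y^d\in P$.

Let $\cA_0$ be the span of all terms of all such sequences, and let $\cA$ be the span of $P\cA_0$. Then $\ker\partial\subset\cA$ and $\Phi\cA\subset\partial\cA_0\subset\partial\cA$. As $\cA$ is $P$--invariant, it is the sum of its components $\cA_e\subset\Omega^{n_e}$. By \eqref{e:echelon}, $\cA_e=U_e\Omega$ for a subspace $U_e\subset Z_e^{n_e}$. Both $B_et_e\cA_e$ and $A_e\cA_e$ lie in $\partial\cA$. So the subsheaf $U$ of $V_\cZ$ generated by the $U_e$ has $\bigoplus_vU_v=\partial\cA$, and
\[
\ex(U)=\dim\cA-\dim\partial\cA=\dim\ker\partial.
\]

For the second inequality we enlarge $\cZ$ until it has an automorphism. Given fields $D\subset Z$, consider the star with leaves indexed by $\zz$, with $D$ at the center and on the edges, and with $Z$ at each leaf. Let $Z^\infty_D$ be its generic field. Shifting the leaves defines an automorphism $\sigma$ of $Z^\infty_D$.

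The fixed field of $\sigma$ is $D$. Indeed, a fixed element $a$ lies in the field generated by some finite set $I$ of leaves, and hence also in the field generated by the leaves outside $I$. By (L3) there is a derivation into $Z^\infty_D\otimes_DZ^\infty_D$ which is $z\mapsto z\otimes1-1\otimes z$ on the leaves in $I$, and zero on the others. Evaluating it on $a$ in both ways gives $a\otimes1=1\otimes a$.

Now let $e$ be an edge of $T$ with an endpoint $v$. The star of $D'_v\subset\Omega$ is an extension of the star of $D_e\subset Z_e$. The group $F_e$ acts on the larger star by conjugation, and acts trivially on the smaller one. Its fixed field in $D'_v$ is $D_e$, by (1) and Lemma \ref{l:galois}. So Lemma \ref{l:descent} gives an embedding
\[
(Z_e)^\infty_{D_e}\subset\Omega^\infty_{D'_v}.
\]
It is the inclusion on each leaf, and so it commutes with $\sigma$.

For each edge $e$ of $Y$, apply this to $e$ at the vertex $e^+$, and to the translate $t_ee$ at the vertex $e^-$. Conjugation by $t_e$ identifies the stars of these two edges. We obtain a graph of fields $\cZ^\infty$ with edge fields $(Z_e)^\infty_{D_e}$ and vertex fields $\Omega^\infty_{D'_v}$. It contains $\cZ$ by way of the leaves indexed by $0$. The automorphism $\sigma$ of $\cZ^\infty$ is trivial on $\cD$ and has fixed edge fields $D_e$. A second application of Lemma \ref{l:descent} gives $\mex(V_\cZ)\le\mex(V_{\cZ^\infty})=\mex(V)$.
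\end{proof}

To verify condition (1) we use a classical result. A field containing the group ring $K[F]$, and generated by it, is \emph{Hughes-free} if it has the following property. Whenever $H\le F$ is finitely generated and $H/H_0$ is infinite cyclic, generated by $hH_0$, the powers of $h$ are left linearly independent over $\gen{K[H_0]}$. By theorems of Hughes \cite{Hughes} and Lewin \cite{Lewin}, the universal field of fractions of $K[F]$ is the unique Hughes-free field. It is a localization of $K[F]$. Since $K[F]$ is the ring of a graph of fields, Proposition \ref{p:generic} shows that it is the canonical field.

\begin{remark}\label{r:free}
Suppose that $K'=\gen{K[F]}\subset\Omega$ is Hughes-free and that each $\gen{K'[G_v]}$ is canonical. Then condition (1) holds by (L1), because $K'[G_v]$ is a localization of $K[F\rtimes G_v]$.
\end{remark}

\subsection{Lifting from characteristic $p$}
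Fix a prime $p$. By a \emph{valuation ring} we mean a domain $O$, not necessarily commutative, in which $p$ is a nonzero nonunit and every nonzero element is a power of $p$ times a unit. Then $K=O[1/p]$ and $k=O/pO$ are fields.

Let $G\in\cH$ act on $O$, and let $E$ be the canonical field of $k[G]$. Let $\Sigma$ be the set of square matrices over $O[G]$ that become invertible over $E$. Put
\[
\Lambda=O[G]_\Sigma,\qquad O(G)=\Lambda\Big/\bigcap_jp^j\Lambda.
\]

\begin{lemma}\label{l:lift}
$O(G)$ is a valuation ring with residue field $E$.
\end{lemma}
\begin{proof}
By (L2), $\Lambda$ is local with residue field $E$. Also $\Lambda/p\Lambda=k[G]_\Sigma=E$. So every element outside $\bigcap_jp^j\Lambda$ is a power of $p$ times a unit. It remains to show that $p^{j-1}\notin p^j\Lambda$ for all $j\ge1$.

Take a free resolution of $E$ over $k[G]$, and lift its terms to a graded free $O[G]$--module $C$. We construct lifts $d_j$ of the differential with $d_j^2\equiv0\bmod p^j$. Any lift serves as $d_1$. If $d_j^2=p^j\theta$, then $\theta$ commutes with $d_j$. So it represents a class in
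\[
\Ext^2_{k[G]}(E,E)=\Hom_E\big(\Tor_2^{k[G]}(E,E),E\big)=0.
\]
Hence $\theta\equiv d_jh+hd_j\bmod p$ for some $h$, and we put $d_{j+1}=d_j-p^jh$.

The complex $(C/p^jC,d_j)$ is filtered by $j$ copies of the resolution. So its zeroth homology $Q$ satisfies $p^iQ/p^{i+1}Q\cong E$ for $0\le i<j$. Matrices in $\Sigma$ therefore act bijectively on columns over $Q$, and $Q$ is a $\Lambda$--module. It is killed by $p^j$ but not by $p^{j-1}$.
\end{proof}

Suppose that $H\le G$ preserves a valuation subring $O_1\subset O$. Since canonical fields restrict to canonical fields, there is a homomorphism $O_1(H)\to O(G)$. Like every homomorphism of valuation rings, it is injective. It identifies $O_1(H)[1/p]$ with the subfield generated by $O_1[H]$.

\begin{proposition}\label{p:padic}
$O(G)[1/p]$ is the canonical field of $K[G]$.
\end{proposition}
\begin{proof}
We use induction on the height, for all $O$ at once. The case of the trivial group is clear. Let $T$ be a reducing tree and let $F$ be as above. Put $O'=O(F)$ and $K'=O'[1/p]$. By uniqueness of canonical fields, $G$ acts on $O'$. The field $K'$ contains $K[F]$ and is Hughes-free. Indeed, a nontrivial linear relation of either kind could be scaled by a power of $p$ so that it reduced to a nontrivial relation in the canonical field of $k[F]$.

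Put $\Omega=O'(G)[1/p]$. By induction its subfields $\gen{K[G_v]}$ and $\gen{K'[G_v]}$ are canonical. In view of Theorem \ref{t:canonical}(2) and Remark \ref{r:free}, it is enough to check condition (2) of Proposition \ref{p:criterion}.

After normalizing, a twisted realization restricts to a homomorphism $\rho:O[G]\to\Mat_d(O'(G))$. Its values are lower triangular, and each diagonal entry is given by the standard map. So $\rho$ inverts $\Sigma$ and extends to $\Lambda$. The extension kills $\bigcap_jp^j\Lambda$, and so is defined on the field $O(G)[1/p]$. It agrees with the normalized realization on each $D_v$, since it does so on $O[G_v]$. The matrix $\partial$ has entries in this field, where it is equivalent to a diagonal matrix of zeros and ones. Applying $\rho$ gives $\rk\partial_y=d\rk\partial$.
\end{proof}

\subsection{Von Neumann ranks}
Let $\cN(G)$ be the group von Neumann algebra and $\cU(G)$ its algebra of affiliated operators. Let $\cL(G)$ be the division closure of $\cc[G]$ in $\cU(G)$. When $\cL(G)$ is a field, ranks over it are von Neumann ranks \cite[Chapter 10]{Luck}. The following is the Atiyah Conjecture for $\cH$. It is proved in \cite[Corollary D]{SA} for the torsion-free groups in a larger class.

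\begin{theorem}[\cite{SA}]\label{t:atiyah}
If $G\in\cH$, then $\cL(G)$ is a field.
\end{theorem}

\begin{proposition}\label{p:linnell}
Let $G\in\cH$ act on a group $N\in\cH$, and put $K=\cL(N)$. Then $\cL(N\rtimes G)$ is the canonical field of $K[G]$.
\end{proposition}
\begin{proof}
We use induction on the height of $G$, for all $N$ at once. With $T$ and $F$ as before, put $K'=\cL(N\times F)$ and $\Gamma=(N\times F)\rtimes G$. Then $K'$ and $\Omega=\cL(\Gamma)$ are fields by Theorem \ref{t:atiyah}. Coset representatives of a normal subgroup are linearly independent over the affiliated operators of that subgroup \cite[Chapter 10]{Luck}. Hence $K'$ is a Hughes-free field for $K[F]$. As in the previous proof, only condition (2) of Proposition \ref{p:criterion} remains to be checked.

For matrices $z_e\in\Mat_d(\cc[F_e])$, let $\Delta(z)$ be the matrix whose columns at $e$ are
\[
A_e(1-z_e)-B_et_e(1+z_e).
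\]
Suppose that the $1-z_e$ are invertible. Then $\Delta(z)$ has the same rank as the map obtained from $\partial$ by replacing $t_e$ with $t_eu_e$, where $u_e=(1+z_e)(1-z_e)^{-1}$.

If the $z_e$ are skew-adjoint, then the $u_e$ are unitaries in $\Mat_d(\cN(F))$. After normalizing, this realization sends $\gamma\in N\rtimes G$ to $c(\gamma)\gamma$, where $c(\gamma)$ is a unitary in $\Mat_d(\cN(F))$. The trace of $c(\gamma)\gamma$ is zero for $\gamma\ne1$. So we obtain an embedding $\cN(N\rtimes G)\to\Mat_d(\cN(\Gamma))$ that preserves normalized traces. Its extension to affiliated operators preserves normalized ranks, and agrees with the realization on each $D_v$. Hence $\rk\Delta(z)=d\rk\partial$.

An arbitrary $z$ has the form $z'+\sqrt{-1}\,z''$, with $z'$ and $z''$ skew-adjoint. The matrix $\Delta(z'+sz'')$ can be diagonalized over the principal ideal domain $\Omega[s]$, and a nonzero polynomial has finitely many central roots. So its rank, as a function of $s\in\cc$, is maximal outside a finite set. The rank is $d\rk\partial$ for all real $s$, and therefore $\rk\Delta(z)\le d\rk\partial$. Finally take $z_e=y_e(2+y_e)^{-1}$, for which $u_e=1+y_e$.
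\end{proof}

\begin{theorem}\label{t:compare}
Let $G\in\cH$, and let $E$ be the canonical field of $\ff_p[G]$. The von Neumann rank of a matrix over $\zz[G]$ is at least its rank over $E$. If $G$ is of type $FP_\infty$, then
\[
b^{(2)}_j(G)\le\dim_EH_j(G;E)\qquad\text{for all }j.
\]
\end{theorem}
\begin{proof}
By Proposition \ref{p:linnell} with $N$ trivial, $\cL(G)$ is canonical. Hence so is its subfield $\gen{\qq[G]}$. By Proposition \ref{p:padic} with $O=\zz_{(p)}$, this subfield is $O(G)[1/p]$. A square submatrix that is invertible over $E$ is invertible over $O(G)$, which gives the first statement. For the second, apply the first to the differentials of a resolution of $\zz$ by finitely generated free $\zz[G]$--modules.
\end{proof}

\section{The Singer Conjecture}\label{s:singer}
We turn to the conjectures that motivated these constructions.

\begin{conjecture}[Singer]
If $M$ is a closed aspherical $n$--manifold, then $b_j^{(2)}(\pi_1M)=0$ whenever $2j\ne n$.
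\end{conjecture}

\begin{conjecture}[Action Dimension Conjecture, Davis and Okun \cite{DO}]
If $G$ acts properly on a contractible $n$--manifold, then $b^{(2)}_j(G)=0$ whenever $2j>n$.
\end{conjecture}

The next lemma is Choi's diagonal argument. We need it with compact supports, so we recall the proof. Tensor products are over $\ff_2$.

\begin{lemma}[Choi {\cite[Proposition 4.4]{Choi}}]\label{l:diagonal}
Let $W$ be a local system of $\ff_2$--vector spaces on a manifold $X$. If $H_c^j(X;W\otimes W)=0$ for all $j<n$, then $H^j_c(X;W)=0$ whenever $2j<n$.
\end{lemma}
\begin{proof}
Let $\nu$ be the sum of the identity and the flip on $W\otimes W$. Let $S$ be its kernel and $I\subset S$ its image. The map $w\mapsto w\otimes w$ induces an isomorphism $W\cong S/I$. Suppose that $2q<n$ and that $H^j_c(W)=0$ for $j<q$. For $j\le q$ the long exact sequences give
\[
H^j_c(S)\cong H_c^{j-1}(I)\hookrightarrow H_c^{j-1}(S).
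\]
Hence $H^q_c(S)=0$.

Let $a$ be a compactly supported singular $q$--cocycle with values in $W$. Steenrod's products $c_i=a\smile_ia$ are compactly supported $(2q-i)$--cochains with values in $W\otimes W$. They satisfy $\delta c_0=0$ and $\delta c_{i+1}=\nu c_i$, and $c_q(\sigma)=a(\sigma)\otimes a(\sigma)$ on each $q$--simplex $\sigma$. We find cocycles $c_i'\equiv c_i\bmod I$, starting with $c'_0=c_0$. By hypothesis $c_i'=\delta b_i$ for a compactly supported $b_i$, and we put $c'_{i+1}=c_{i+1}+\nu b_i$. Its coboundary is $\nu(c_i+c_i')=0$. Now $c_q'$ is an $S$--valued cocycle that lifts $a$. Since $H^q_c(S)=0$, the class of $a$ is zero.
\end{proof}

\begin{proposition}\label{p:modtwo}
Suppose that $G\in\cH$ acts properly on a contractible $n$--manifold, and let $E$ be the canonical field of $\ff_2[G]$. Then $H_j(G;E)=0$ whenever $2j>n$.
\end{proposition}
\begin{proof}
We may discard the boundary. The action is free because $G$ is torsion-free, so the quotient $X$ is an aspherical manifold. By uniqueness of canonical fields, $g\mapsto g^{-1}$ extends to an anti-automorphism of $E$. This identifies the two local systems on $X$ given by left and right multiplication on $E$. Poincar\'e duality and Theorem \ref{t:canonical}(3) give
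\[
H^i_c(X;E\otimes E)\cong H_{n-i}(G;E\otimes E)\cong\Tor_{n-i}^{\ff_2[G]}(E,E)=0\qquad(i<n).
\]
By Lemma \ref{l:diagonal}, $H_{n-i}(G;E)\cong H^i_c(X;E)=0$ whenever $2i<n$.
\end{proof}

The $L^2$--Betti numbers of a finite index subgroup are proportional to those of the whole group. So Proposition \ref{p:modtwo} and Theorem \ref{t:compare} give the following.

\begin{theorem}\label{t:action}
Let $G$ be a group of type $FP_\infty$ with a finite index subgroup in $\cH$. If $G$ acts properly on a contractible $n$--manifold, then $b_j^{(2)}(G)=0$ whenever $2j>n$.
\end{theorem}

\begin{theorem}\label{t:singer}
Let $M$ be a closed aspherical topological $n$--manifold whose fundamental group has a finite index subgroup in $\cH$. Then $b_j^{(2)}(\pi_1M)=0$ whenever $2j\ne n$.
\end{theorem}
\begin{proof}
A closed manifold has the homotopy type of a finite complex, so $\pi_1M$ is of type $FP_\infty$. Theorem \ref{t:action} applies to its action on the universal cover. The degrees below the middle follow by Poincar\'e duality.
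\end{proof}

\begin{remark}
Suppose that $\pi_1M\in\cH$. Then Proposition \ref{p:modtwo} and Poincar\'e duality show that $H_*(M;E)$ is also concentrated in the middle dimension. This already gives the sign of the Euler characteristic, without Section \ref{s:ranks}. The analogous vanishing in odd characteristic is false, even for torsion-free subgroups of right-angled Coxeter groups (see \cite{AOS} and the discussion in \cite{Chen}). The conjectures for arbitrary fundamental groups are not settled here. For instance, no infinite group with Property T is virtually in $\cH$.
\end{remark}

The Euler characteristic is the alternating sum of the $L^2$--Betti numbers. By Atiyah's $L^2$--index theorem \cite{Atiyah}, the middle one bounds the absolute value of the signature. We conclude as follows.

\begin{corollary}
Let $M$ be a closed aspherical $2m$--manifold whose fundamental group has a finite index subgroup in $\cH$. Then $(-1)^m\chi(M)\ge0$. If $m$ is even and $M$ is smooth and oriented, then $\chi(M)\ge|\operatorname{sign}(M)|$.
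\end{corollary}

\end{document}
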